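\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\usepackage[a4paper,margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{quest}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Ku}{\mathcal{K}u}
\newcommand{\oh}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\sh}[1]{\langle #1\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\coker}{coker}

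\begin{document}

\title[Abel--Jacobi theorem for zero-cycles on surfaces]{The Abel--Jacobi theorem for zero-cycles on surfaces via linear systems and Kuznetsov component}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be a smooth projective surface over a field $k$ of characteristic zero and let $S^{[d]}$ be its Hilbert scheme of $d$ points. If $S$ has negative Kodaira dimension and $d$ is large, we show that the $R$-equivalence classes of $k$-points of $S^{[d]}$ correspond bijectively to the rational equivalence classes of zero-cycles of degree $d$ on $S$. No other surface has this property over all extensions of $k$. When $S$ is a cubic surface, with or without a rational point, we use its Kuznetsov component to show that $d\geq 8$ suffices. In particular every zero-cycle of degree at least $8$ on a smooth cubic surface is equivalent to an effective one, which lowers Voisin's bound $18$.
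\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $C$ be a smooth projective geometrically connected curve of genus $g$ over a field $k$. Every zero-cycle of degree $d\geq g$ on $C$ is equivalent to an effective one, and two equivalent effective cycles are joined by a pencil. Thus
$$C^{(d)}(k)/R\cong \CH_0(C)_d\qquad (d\geq g),$$
where $R$ is Manin's equivalence relation, generated by rational curves over $k$, and $\CH_0(C)_d$ is the set of classes of degree $d$. These two statements are the forms which the theorems of Jacobi and Abel take over an arbitrary field.

Now let $S$ be a smooth projective surface. The Hilbert scheme $S^{[d]}$ is again smooth and projective, and we have the cycle map
$$\cl_d:S^{[d]}(k)/R\longrightarrow \CH_0(S)_d .$$
For geometrically rational surfaces, the comparison of $R$-equivalence with rational equivalence goes back to \cite{CTC}. The map $\cl_1$ is bijective for Ch\^atelet surfaces and for conic bundles of degree $4$ with a rational point \cite{CTC,CTSk}, but it need not be surjective for del Pezzo surfaces of degree $2$ \cite[Remarque 4.3]{CT20}. As for curves, one should therefore let $d$ grow. The problem we address is whether $\cl_d$ becomes bijective, and for which surfaces.

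The half of this problem which corresponds to Jacobi's theorem has been much studied. Extending \cite{Cor,CTC}, Colliot-Th\'el\`ene \cite{CT20} shows that $\cl_d$ is surjective for large $d$ if $S$ is geometrically rational with a rational point. He argues case by case through the $k$-birational classification, and his bound for cubic surfaces is $10$. Voisin \cite{Voi} improves the bounds for del Pezzo surfaces, and obtains $18$ for cubic surfaces without assuming a rational point. For the half which corresponds to Abel's theorem, there is a classical stable statement: equivalent effective cycles are joined by rational curves after an auxiliary cycle of uncontrolled degree is added to both (see \cite[Example 1.6.3]{Ful} and \cite{Kra}). The difficulty is to cancel the auxiliary cycle.

\subsection{Main Results}
The first main result solves the problem for all surfaces in characteristic zero.

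\begin{theorem}[Theorem \ref{thm_negative} and Proposition \ref{prop_converse}]\label{thm_first}
Let $S$ be a smooth projective geometrically connected surface over a field $k$ of characteristic zero. The following are equivalent.\\
$(1)$ The Kodaira dimension of $S$ is negative.\\
$(2)$ There is an integer $d_0$ such that $\cl_d:S^{[d]}(K)/R\rightarrow \CH_0(S_K)_d$ is bijective for all $d\geq d_0$ and all field extensions $K/k$.\\
If $H$ is very ample with $K_S\cdot H<0$, one can take $d_0=2e(9e^2+q)^2$, where $e=H^2$ and $q=h^1(\oh_S)$.
\end{theorem}

The proof uses neither a rational point nor the $k$-birational classification. As a consequence, for $d\geq d_0$ the set $S^{[d]}(k)/R$ is empty or a torsor under the group $A_0(S)$ of classes of degree zero. By \cite{CT83} it is therefore finite if $S$ is geometrically rational and $k$ is a number field.

We prove that adding a fixed linear section of $S$ is bijective on $R$-equivalence classes. The incidence varieties we use come from the method of Coray \cite{Cor,CT20}. Stable birational equivalences between Hilbert schemes of points were obtained along these lines by Ma \cite{Ma} and Porzio \cite{Por}. We need to know which map such an equivalence induces on $R$-equivalence classes, and we determine it in the birational category of Kahn and Sujatha \cite{KS}.

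The bound in Theorem \ref{thm_first} is crude. For a cubic surface we descend to small degrees inside the Kuznetsov component $\Ku(S)=\oh_S^{\perp}\subset D^b(S)$. This gives the second main result.

\begin{theorem}[Theorem \ref{thm_cubic}]\label{thm_second}
Let $S$ be a smooth cubic surface over a field $k$ of characteristic zero and let $d\geq 8$.\\
$(1)$ Two $k$-points of $S^{[d]}$ are $R$-equivalent if and only if their cycles are rationally equivalent.\\
$(2)$ Every zero-cycle of degree $d$ on $S$ is rationally equivalent to an effective one.
\end{theorem}

The case of main interest is $S(k)=\emptyset$. All degrees are then divisible by $3$ \cite{AS}, so $(2)$ adds the degrees $9$, $12$ and $15$ to Voisin's range. The proof attaches objects of $\Ku(S)$ to points of $S$, and exact triangles to linear sections. Such objects and triangles are used for other Fano varieties in \cite{APR,LZ}. We then compare parameter spaces of objects by forming extensions with a fixed object, as is done for complex cubic threefolds in \cite[Section 6]{LLPZ}. The passage from subschemes to objects of $\Ku(S)$ is a higher rank version of the Serre construction used in \cite{Voi}.

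\subsection{Organization of the article}
Section~\ref{sec_surfaces} contains the proof of Theorem~\ref{thm_first}. In Section~\ref{sec_objects} we describe the objects of $\Ku(S)$ defined by finite subschemes of a cubic surface. In Section~\ref{sec_R} we study $R$-equivalence on their parameter spaces and deduce Theorem~\ref{thm_second}. Section~\ref{sec_questions} records what we leave open in small degrees.

\medskip
\textbf{Notations}: The field $k$ has characteristic zero and $\bar k$ is an algebraic closure. Varieties are integral. We write $\cl(Z)$ for the class of a finite subscheme $Z$ in $\CH_0(S)$.

\section{Zero-cycles on surfaces of negative Kodaira dimension}\label{sec_surfaces}

In this section $S$ is a smooth projective geometrically connected surface and $H$ is a very ample divisor. We fix a reduced intersection $P$ of two members of $|H|$. It has length $e=H^2$.

\subsection{The monoid of $R$-equivalence classes}
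For a smooth $k$-variety $Y$, let $\pi(Y)$ be the set of morphisms $\operatorname{Spec}k\to Y$ in the category obtained from smooth $k$-varieties by inverting the birational morphisms.

\begin{theorem}[{\cite[Theorems 1 and 3]{KS}}]\label{thm_KS}
$(1)$ If $Y$ is proper, the natural map $Y(k)\to\pi(Y)$ identifies $\pi(Y)$ with $Y(k)/R$.\\
$(2)$ A dominant morphism of smooth varieties with purely transcendental extension of function fields induces a bijection on $\pi$.
\end{theorem}

Thus every rational map of smooth varieties, dominant or not, induces a map on $\pi$. This is compatible with composition whenever the image of the first map meets the domain of the second. For a smooth scheme of finite type, $\pi$ means the disjoint union over the connected components.

By $(1)$, $\pi$ commutes with products of Hilbert schemes. The rational maps $S^{[a]}\times S^{[b]}\dashrightarrow S^{[a+b]}$ given by disjoint union therefore make $M=\coprod_{d\geq0}\pi(S^{[d]})$ a commutative monoid. We write $[Z]\in M$ for the class of a finite subscheme. For an effective cycle $z=\sum n_x x$ we put $[z]=\sum n_x[x]$.

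\begin{lemma}\label{lem_cycle}
If $Z$ is a finite subscheme with cycle $z$, then $[Z]=[z]$. The map $\cl:M\to \CH_0(S)$ is additive.
\end{lemma}
\begin{proof}
Choose $Z'\subset Z$ with $\mathcal I_{Z'}/\mathcal I_Z\cong k(x)$ for a closed point $x$. Let $a$ be the length of $Z'$ and $r$ the degree of $x$. Let $Y\subset S^{[a]}\times S^{[a+r]}$ be the scheme of nested pairs whose quotient of ideals is supported at $r$ distinct geometric points. \'Etale locally, $Y$ is a product of Hilbert schemes and of nested Hilbert schemes $S^{[b,b+1]}$, which are smooth and irreducible \cite{Che}. So $Y$ is smooth, and the reduced pairs are dense in it. The smaller subscheme and the support of the quotient give a birational morphism $Y\to S^{[a]}\times S^{[r]}$, and $Y\to S^{[a+r]}$ extends the disjoint union. Evaluating at $(Z',Z)$ gives $[Z]=[Z']+[x]$, and the first claim follows by induction.

Every effective cycle is the cycle of a subscheme, as one sees by taking successive kernels of surjections $\mathcal I_{Z'}\to k(x)$. This gives the second claim.
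\end{proof}

\begin{lemma}\label{lem_stable}
$(1)$ For every effective cycle $w$ there are an effective cycle $w'$ and an integer $N$ with $[w]+[w']=N[P]$.\\
$(2)$ If $z,z'$ are rationally equivalent effective cycles, then $[z]+N[P]=[z']+N[P]$ for some $N$.
\end{lemma}
\begin{proof}
$(1)$ For large $r$, a subscheme with cycle $w$ lies in a finite intersection of two members of $|rH|$. The pairs of sections of $\oh_S(rH)$ with finite common zero scheme form an open subset of an affine space, which maps to $S^{[r^2e]}$. It contains the $r$-th powers of the two equations of $P$, whose zero scheme has cycle $r^2P$. We conclude by Lemma \ref{lem_cycle}.

$(2)$ Let $\varphi$ be a nonconstant function on an integral curve in $S$. Its general fibres define a rational map from $\mathbb P^1$ to a Hilbert scheme, which extends to a morphism. The cycles over $0$ and $\infty$ are the push-forwards of the zeros and of the poles of $\varphi$ on the normalization. Summing over finitely many curves, we get effective cycles $w_0,w_\infty$ with $z+w_\infty=z'+w_0$ and $[w_0]=[w_\infty]$. Now apply $(1)$ to $w_0$.
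\end{proof}

\subsection{Adding a linear section}
We now show that $[P]$ can be cancelled in large degree.

\begin{proposition}\label{prop_addP}
Assume $\delta:=-K_S\cdot H>0$ and let $q=h^1(\oh_S)$. For $d\geq 2e(9e^2+q)^2$, adding $[P]$ is a bijection $\pi(S^{[d]})\to\pi(S^{[d+e]})$.
\end{proposition}
\begin{proof}
Let $P'$ be a second reduced intersection of two members of $|H|$, disjoint from $P$. Let $\tilde S$ be the blow-up of $P\cup P'$, with exceptional divisors $\Theta$ and $\Theta'$. The two pencils embed $\tilde S$ in $S\times\mathbb P^1\times\mathbb P^1$. Hence
$$D=nH-\Theta-m\Theta'=(n-m-1)H+(H-\Theta)+m(H-\Theta')$$
is very ample for $m\geq1$ and $n\geq m+2$. Its smooth members are geometrically connected of genus
$$g(n,m)=1+\tfrac12\bigl(en^2-\delta n-em(m-1)\bigr).$$
Since $K_S\cdot H<0$, we have $h^2(\oh_S)=h^2(D)=0$, and Riemann--Roch gives
\begin{equation}\label{eq_RR}
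\dim|D|\geq g(n,m)-1+\delta n-e(m+1)-q .
\end{equation}

\textbf{Step I}: We choose $n,m$ such that $D$ is very ample and
\begin{equation}\label{eq_window}
g(n,m)\leq d,\qquad d+e\leq\dim|D| .
\end{equation}
Let $n$ be the least positive integer with $g(n,1)>d$. Then $d<en^2/2$, so $n>18e^2+2q$. Moreover $g(n,1)-d\leq g(n,1)-g(n-1,1)<en$. Let $m\geq2$ be the least integer with $g(n,m)\leq d$. The inequality $g(n,m-1)>d$ has two consequences:
$$(m-1)(m-2)<2n,\qquad d+e\leq g(n,m)+em-1 .$$
The first gives $m<\sqrt{2n}+2$, so $n\geq m+2$. Using $2e\sqrt{2n}\leq n/2+4e^2$, we get
$$2em+e+q\leq n/2+4e^2+5e+q\leq n\leq \delta n .$$
Together with \eqref{eq_RR} and the second consequence, this proves \eqref{eq_window}.

\textbf{Step II}: Let $\cC$ be the universal curve over the open set of smooth members of $|D|$, and let $\cC^{(j)}$ be its relative symmetric power. It is a smooth variety. We have a rational map $\rho_j:\cC^{(j)}\dashrightarrow S^{[j]}$, defined at the reduced divisors whose points have distinct images in $S$. We claim that $\rho_j$ is bijective on $\pi$ for $j\leq\dim|D|$.

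Let $U\subset\tilde S^{[j]}$ be the open set of subschemes imposing independent conditions on $|D|$. The pairs $(C,Z)$ with $Z\in U$ and $Z\subset C\in|D|$ form a projective bundle over $U$. On a smooth member $C$, the sections of $D$ restrict to a vector space of dimension $\dim|D|\geq j$, so $j$ general points of $C$ give a point of $U$. Hence $\cC^{(j)}$ and this projective bundle have a common nonempty open subset. The claim follows from Theorem \ref{thm_KS}.

\textbf{Step III}: On each smooth member, $\Theta$ cuts a reduced divisor of degree $e$ which maps isomorphically onto $P$. Let $s:\cC^{(d)}\to\cC^{(d+e)}$ be the addition of this divisor. For general $Z$ we have $\rho_{d+e}(s(Z))=\rho_d(Z)\sqcup P$. By Step II it suffices to show that $s$ is bijective on $\pi$. Consider
$$Y=\{(C,Z,Z'):\ H^1(C,\oh_C(Z))=0,\ Z'\in|Z+\Theta|_C|\}.$$
This is a projective bundle over the open set $\{H^1(\oh_C(Z))=0\}$ of $\cC^{(d)}$, which is nonempty because $d\geq g(n,m)$. It is also a projective bundle over the open set $\{H^1(\oh_C(Z'-\Theta))=0\}$ of $\cC^{(d+e)}$, with fibres of dimension $d-g(n,m)\geq0$. Both bundles are projectivizations of direct images of line bundles, so both projections are bijective on $\pi$. Finally $Z\mapsto(Z,s(Z))$ is a section of the first projection, and its composite with the second one is $s$.
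\end{proof}

\begin{theorem}\label{thm_negative}
If $S$ has negative Kodaira dimension, there is a very ample $H$ with $K_S\cdot H<0$. For any such $H$, any extension $K/k$ and any $d\geq 2e(9e^2+q)^2$, the map $\cl_d$ for $S_K$ is bijective.
\end{theorem}
\begin{proof}
The surface $S_{\bar k}$ is birationally ruled, so it carries a nef divisor of negative canonical degree. Adding a large multiple of it to an ample divisor gives an ample divisor of negative canonical degree. A multiple of the sum of its Galois conjugates is the required $H$. The bound does not change under field extension, so we may take $K=k$.

Injectivity follows from Lemma \ref{lem_stable}$(2)$ and Proposition \ref{prop_addP}. Let $z$ be any zero-cycle of degree $d$. Choose an effective $w$ such that $z+w$ is effective, and choose $w',N$ as in Lemma \ref{lem_stable}$(1)$. By Proposition \ref{prop_addP}, $[z+w+w']=[Z]+N[P]$ for some $Z\in S^{[d]}(k)$. Applying $\cl$, we find that $Z$ is rationally equivalent to $z$.
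\end{proof}

The following converse completes the proof of Theorem \ref{thm_first}.

\begin{proposition}\label{prop_converse}
Assume that $k$ is uncountable and algebraically closed, and that $S$ has nonnegative Kodaira dimension. If $\cl_d$ is surjective, then $\cl_{d+1}$ is not injective.
\end{proposition}
\begin{proof}
The canonical bundle of $S^{[d+1]}$ is the line bundle induced by $\omega_S$ through the Hilbert--Chow morphism. So $S^{[d+1]}$ has a nonzero pluricanonical form and is not uniruled. A very general $Z\in S^{[d+1]}(k)$ therefore lies on no rational curve, and is alone in its $R$-equivalence class. Take a point $x\notin Z$. By assumption $Z-x$ is equivalent to an effective cycle $z'$. A subscheme with cycle $z'+x$ is different from $Z$ and rationally equivalent to it.
\end{proof}

\section{Finite subschemes of a cubic surface in the Kuznetsov component}\label{sec_objects}

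From now on $S\subset\mathbb P^3$ is a smooth cubic surface with equation $f\in A=k[x_0,\dots,x_3]$. We write $A_Z$ for the homogeneous coordinate ring of a subscheme $Z\subset\mathbb P^3$. In this section we describe the objects of $\Ku(S)$ defined by the rings $A_Z$ for finite $Z\subset S$.

\subsection{Matrix factorizations}
By \cite{Orl}, $\Ku(S)$ is equivalent to the homotopy category of graded matrix factorizations of $f$. We work in this model, with the following conventions.

Give the variables $x_i$ \emph{weight} $2$. A \emph{factorization} $E=(W,D)$ consists of a finite dimensional $\mathbb Z$-graded vector space $W$ and an $A$-linear endomorphism $D$ of $A\otimes W$ of weight $3$ with $D^2=f$. The maps $\varphi$ from $E$ to $E'$ form a complex with differential $D'\varphi-(-1)^{j}\varphi D$ in weight $j$. We denote its cohomology in weight $j$ by $\Hom^j(E,E')$, and morphisms are the elements of $\Hom=\Hom^0$. Lowering all weights by $1$ and changing the sign of $D$ gives an autoequivalence $\sh1$, and $\Hom^j(E,E')=\Hom(E,E'\sh j)$.

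The shift of the triangulated structure is $\sh3$, so $\Ext^1=\Hom^3$ and $\Ext^2=\Hom^6$. A closed map $\gamma$ of weight $3$ from $E''$ to $E'$ defines the factorization
\begin{equation}\label{eq_ext}
E_\gamma=\left(W'\oplus W'',\begin{pmatrix}D'&\gamma\\0&D''\end{pmatrix}\right),
\end{equation}
and every exact triangle is isomorphic to one of the form $E'\to E_\gamma\to E''$. A \emph{trivial} factorization has a basis $t,t'$ with $Dt=t'$ and $Dt'=ft$. We use the following standard facts \cite{Eis,Buc,Orl}.

\begin{itemize}
\item Over a field, two factorizations are isomorphic in the homotopy category if and only if they become conjugate after adding trivial summands.
\item Let $\coker E$ be the cokernel of $D$ from the odd part to the even part. This functor is an equivalence onto the graded singularity category of $A_S$. So a finitely generated graded $A_S$-module $N$ defines a factorization $N^{\st}$, and short exact sequences give exact triangles. We have $N(1)^{\st}=N^{\st}\sh2$, and $N^{\st}=0$ if $N$ has finite projective dimension.
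\item $\Hom^{\bullet}(E,N^{\st})$ is the cohomology of $\Hom_A(A\otimes W,N)$ for composition with $D$.
\end{itemize}

\subsection{The objects attached to points}
In the rest of this section we work over $\bar k$. For $x\in S$ and $i\in\mathbb Z$ we put $\cP_i(x)=A_x^{\st}\sh i$. Let $\ell_1,\ell_2,\ell_3$ be linear equations of $x$ and write $f=\sum\ell_iq_i$. Then $\cP_0(x)$ is the Koszul factorization of this expression \cite[Section 2]{Dyc}. That is, $W$ is the exterior algebra on $e_1,e_2,e_3$ of weight $-1$, and $D=\sum\ell_i\iota_i+\sum q_i\,e_i\wedge$, where $\iota_i$ is the contraction dual to $e_i$.

\begin{lemma}\label{lem_table}
The space $\Hom^j(\cP_0(x),\cP_0(y))$ vanishes unless $0\leq j\leq4$. In this range its dimension is as follows.
\begin{center}
\begin{tabular}{c|ccccc}
$j$&$0$&$1$&$2$&$3$&$4$\\ \hline
$x\neq y$&$0$&$1$&$2$&$1$&$0$\\
$x=y$&$1$&$2$&$2$&$2$&$1$
\end{tabular}
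\end{center}
\end{lemma}
\begin{proof}
Write $A_y=\bar k[u]$. We have to compute the cohomology of $\Lambda(\xi_1,\xi_2,\xi_3)\otimes\bar k[u]$, where $\xi_i$ has weight $1$, for the differential $u\,\lambda\wedge+\,u^2\iota_\mu$. Here $\lambda=\sum\ell_i(y)\xi_i$ and $\mu=(q_1(y),q_2(y),q_3(y))$.

If $x\neq y$, then $\lambda\neq0$. The differential is $u\partial$ with $\partial=\lambda\wedge+\,u\iota_\mu$. Contraction with a vector on which $\lambda$ takes the value $1$ is a contracting homotopy for $\partial$. So the cohomology is $\operatorname{im}\partial/u\operatorname{im}\partial\cong\lambda\wedge\Lambda(\xi_1,\xi_2,\xi_3)$.

If $x=y$, then $\lambda=0$, and $\mu\neq0$ because $S$ is smooth at $x$. The same argument gives the cohomology $\Lambda(\ker\mu)\otimes\bar k[u]/(u^2)$.
\end{proof}

Linear sections of $S$ give extensions between these objects. Put $\cK=k^{\st}$, where $k$ is the residue field at the vertex of the cone.

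\begin{lemma}\label{lem_triangle}
$(1)$ If a line meets $S$ transversally in $x,y,z$, then $A_{\{y,z\}}^{\st}\cong\cP_{-1}(x)$, and there is an exact triangle $\cP_{-1}(x)\to\cP_0(y)\to\cP_1(z)$.\\
$(2)$ For every $x\in S$ there is an exact triangle $\cP_0(x)\to\cK\to\cP_1(x)$.
\end{lemma}
\begin{proof}
The ring $A_{\{x,y,z\}}$ is the quotient of $A_S$ by a regular sequence of two linear forms, so it defines the zero object. The sequence $0\to A_x(-2)\to A_{\{x,y,z\}}\to A_{\{y,z\}}\to0$ gives $A_{\{y,z\}}^{\st}\cong\cP_{-4}(x)\sh3$. The two triangles come from
$$0\to A_z(-1)\to A_{\{y,z\}}\to A_y\to0,\qquad 0\to A_x(-1)\to A_x\to\bar k\to0 .\qedhere$$
\end{proof}

We call $E$ \emph{unobstructed} if $\Hom^6(E,E)=0$. By Lemma \ref{lem_table}, a sum
\begin{equation}\label{eq_type}
\bigoplus_{i=1}^{a}\cP_{-1}(x_i)\oplus\bigoplus_{j=1}^{b}\cP_0(y_j)\oplus\bigoplus_{l=1}^{c}\cP_1(z_l)\qquad(x_i\neq z_l\text{ for all }i,l)
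\end{equation}
is unobstructed, and so is every iterated extension of its summands.

\subsection{Subschemes with maximal Hilbert function}
Let $h(j)=1+3j(j+1)/2$, for $j\geq0$, be the Hilbert function of $S$.

\begin{proposition}\label{prop_staircase}
Write $d=h(m-1)+r$ with $m\geq2$ and $0<r\leq3m$, and put
$$(b,c)=\begin{cases}(m,\ m-1-r)& r\leq m-1,\\ (r-m+1,\ 2m-1-r)& m-1\leq r\leq 2m-1,\\ (r-2m+1,\ m)& r\geq 2m-1.\end{cases}$$
There is a reduced subscheme $Z\subset S$ of length $d$ with Hilbert function $\min(h(j),d)$ such that, up to a power of $\sh1$, the object $A_Z^{\st}$ is an iterated extension of $b$ objects $\cP_0(y)$ and $c$ objects $\cP_1(z)$.
\end{proposition}
\begin{proof}
Choose coordinates with $(0:0:0:1)\notin S$, and general scalars $\alpha_i,\beta_j$ for $0\leq i,j\leq m$. The line $L_{ij}=\{x_1=\alpha_ix_0,\ x_2=\beta_jx_0\}$ meets $S$ in three distinct points $z_{ijl}=(1:\alpha_i:\beta_j:\gamma_{ijl})$, $l=0,1,2$. Put
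$$g_{ijl}=\prod_{i'<i}(x_1-\alpha_{i'}x_0)\prod_{j'<j}(x_2-\beta_{j'}x_0)\prod_{l'<l}(x_3-\gamma_{ijl'}x_0).$$
This form is nonzero at $z_{ijl}$ and vanishes at all points which precede $z_{ijl}$ lexicographically.

Let $\Sigma$ consist of all triples with $i+j+l<m$ and of $r$ triples with $i+j+l=m$. We pick the latter first among the $m-1$ triples with $l=2$, then among the $m$ with $l=1$, and last among the $m+1$ with $l=0$. Let $Z=\{z_\sigma:\sigma\in\Sigma\}$. By triangularity, the $g_\sigma$ with $\sigma\in\Sigma$ are independent over $\bar k[x_0]$ in $A_Z$. The submodule which they span has Hilbert function $\min(h(j),d)$, the largest possible for $A_Z$. So they form a $\bar k[x_0]$-basis of $A_Z$.

Now order the lines lexicographically, and filter $A_Z$ by the ideals of elements vanishing on the points of the first few lines. The basis shows that the graded pieces are the modules $A_{Z\cap L_{ij}}(-i-j)$. By Lemma \ref{lem_triangle}, such a piece defines an object $\cP_{-2(i+j)}$, an object $\cP_{-2(i+j)-1}$, or zero, according as $Z\cap L_{ij}$ has one, two or three points. The nonzero objects are the following.
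\begin{itemize}
\item In the first case, $m$ objects $\cP_{2-2m}$ and $m-1-r$ objects $\cP_{3-2m}$.
\item In the second case, $r-m+1$ objects $\cP_{1-2m}$ and $2m-1-r$ objects $\cP_{2-2m}$.
\item In the third case, $r-2m+1$ objects $\cP_{-2m}$ and $m$ objects $\cP_{1-2m}$.\qedhere
\end{itemize}
\end{proof}

\section{$R$-equivalence in the Kuznetsov component}\label{sec_R}

\subsection{Varieties of factorizations}
For a graded $k$-vector space $W$, the factorizations $(W,D)$ form an affine $k$-scheme. Let $U(W)$ be the open subscheme of unobstructed ones. It is smooth: if $\tilde D$ is any lift of $D$ along a small extension of Artin rings, then $\tilde D^2-f$ is a cocycle of weight $6$, hence a coboundary, and $\tilde D$ can be corrected.

\begin{lemma}\label{lem_trivial}
$(1)$ Two morphisms $Y\to U(W)$ from a smooth variety which are conjugate at the generic point induce the same map on $\pi$.\\
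$(2)$ Let $T$ be a trivial factorization. The morphism $U(W)\to U(W\oplus T)$, $E\mapsto E\oplus T$, is injective on connected components, and it induces a bijection on $\pi$ between corresponding components.
\end{lemma}
\begin{proof}
$(1)$ The group $\Gamma$ of weight zero automorphisms of $A\otimes W$ is open in a vector space. So the unit section $U(W)\to\Gamma\times U(W)$ is bijective on $\pi$. The action and the projection are both left inverse to it, hence they agree on $\pi$.

$(2)$ Let $t,t'$ be the basis of $T$, and let $\epsilon$ be the $A$-linear form giving the coefficient of $t'$. The image of our morphism lies in the open set $U'\subset U(W\oplus T)$ where the constant $\epsilon(Dt)$ is nonzero. For $D\in U'$ put $v=Dt$ and $\eta=\epsilon\circ D$. Then
$$\epsilon(v)=\eta(t)\neq0,\qquad\eta(v)=0 .$$
The pairs $(v,\eta)$ of the appropriate weights satisfying these conditions form an open subset $O$ of an affine space, since the last equation determines $\eta(t')$. For such a pair, $\ker\epsilon\cap\ker\eta$ is a complement of $At\oplus Av$ and projects isomorphically onto $A\otimes W$. If the pair comes from $D$, both summands are stable under $D$. Restricting $D$ to $\ker\epsilon\cap\ker\eta$ therefore gives an isomorphism $U'\cong U(W)\times O$. Under it, our morphism is the inclusion of the fibre over a $k$-point of $O$.
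\end{proof}

Let $\cN$ be the quotient of $\coprod_W\pi(U(W))$ by the identifications coming from isomorphisms of graded spaces and from adding trivial summands. By a \emph{component} we mean a connected component $\cM$ of some $U(W)$, up to the same identifications. By Lemma \ref{lem_trivial}, $\cN$ is the disjoint union of the sets $\pi(\cM)$ over all components. Moreover an unobstructed object $E$ over the function field of a smooth variety $Y$ defines a map
$$[E]:\pi(Y)\to\cN ,$$
which depends only on the isomorphism class of $E$ in the homotopy category.

\begin{lemma}\label{lem_degenerate}
Let $E'\to E\to E''$ be an exact triangle over an extension $K$ of $k$, with $E'\oplus E''$ unobstructed. Then $E$ and $E'\oplus E''$ lie in the same component. If $K=k(Y)$ for a smooth variety $Y$, then $[E]=[E'\oplus E'']$.
\end{lemma}
\begin{proof}
Write $E\cong E_\gamma$ as in \eqref{eq_ext}. The $E_{\tau\gamma}$ with $\tau\in\mathbb A^1$ form a family of unobstructed factorizations joining the two objects. For the last claim, the sections $\tau=0$ and $\tau=1$ of $Y\times\mathbb A^1\to Y$ agree on $\pi$.
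\end{proof}

The expressions $f=\sum\ell_iq_i$ with independent $\ell_1,\ell_2,\ell_3$ form an affine bundle over a $\mathrm{GL}_3$-bundle over $S$, hence a geometrically irreducible $k$-variety. So all the sums \eqref{eq_type} with given $a,b,c$ lie in one component, which we denote by $\cM(a,b,c)$. By Lemmas \ref{lem_triangle} and \ref{lem_degenerate},
\begin{equation}\label{eq_relations}
\cM(a+1,b,c+1)=\cM(a,b+1,c),\qquad \cM(a,b,0)\sh1=\cM(0,a,b).
\end{equation}

\subsection{Adding a fixed object}
The next proposition plays the role of Step III in Proposition \ref{prop_addP}.

\begin{proposition}\label{prop_add}
Let $F$ be a factorization over $k$ and let $\cM$ be a component. Suppose that over $\bar k$ there is an exact triangle $F\to E_0\to B_0$ such that $B_0$ lies in $\cM$, the sum $F\oplus B_0$ is unobstructed, and $\Hom^3(F,E_0)=0$. Let $\cM'$ be the component of $F\oplus B_0$. Then the rational map $B\mapsto F\oplus B$ induces a bijection $\sigma:\pi(\cM)\to\pi(\cM')$.
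\end{proposition}
\begin{proof}
Represent $\cM$ in some $U(W)$ and $\cM'$ in $U(W_F\oplus W)$. We consider two schemes.
\begin{itemize}
\item $Y$ consists of the pairs $(B,\gamma)$, where $B\in\cM$ and $\gamma$ is a closed map of weight $3$ from $B$ to $F$, such that $F\oplus B$ is unobstructed and $\Hom^3(F,E_\gamma)=0$.
\item $Y'$ consists of the pairs $(E,\varphi)$, where $E\in\cM'$ and $\varphi$ is a closed map of weight $0$ from $F$ to $E$, such that $\Hom^3(F,E)=0$ and $F\oplus\Cone(\varphi)$ is unobstructed.
\end{itemize}
Where a complex of vector bundles is fibrewise exact at one term, the two adjacent differentials have locally constant rank. Applying this to $\Hom^6(B,F)=0$ and to $\Hom^3(F,E)=0$, we see that $Y$ and $Y'$ are open in vector bundles over open subsets of $\cM$ and $\cM'$. By hypothesis $Y$ is nonempty. The inclusion $F\to E_\gamma$, whose cone is isomorphic to $B$, defines a morphism $j:Y\to Y'$. Hence $Y$ and $Y'$ are smooth varieties with $\pi(Y)=\pi(\cM)$ and $\pi(Y')=\pi(\cM')$.

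By Lemma \ref{lem_degenerate} we have $[E_\gamma]=[F\oplus B]$ on $Y$, so $j$ induces $\sigma$. Put $\rho=[\Cone(\varphi)]:\pi(Y')\to\cN$. The pull-back of $\Cone(\varphi)$ by $j$ is isomorphic to $B$, so $\rho$ takes values in $\pi(\cM)$ and $\rho\sigma=\mathrm{id}$. Lemma \ref{lem_degenerate} on $Y'$ gives $[F\oplus\Cone(\varphi)]=[E]$, that is, $\sigma\rho=\mathrm{id}$.
\end{proof}

We apply this to two objects which are defined over $k$ even if $S$ has no rational point. One is $\cK\sh{-1}$. For the other, let $P$ be a reduced intersection of $S$ with a $k$-line, with geometric points $p_1,p_2,p_3$, and put
$$\cP_{-1}(P)=\Bigl(\bigoplus_{j\geq0}H^0(\oh_P(j))\Bigr)^{\st}\sh{-1}.$$
Over $\bar k$ it is the direct sum of the objects $\cP_{-1}(p_i)$.

\begin{proposition}\label{prop_moves}
$(1)$ Suppose that $b+c\geq4$, or that $b+c=3$ and $c\geq1$. Then adding $\cP_{-1}(P)$ is a bijection $\pi(\cM(0,b,c))\to\pi(\cM(3,b,c))$.\\
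$(2)$ Adding $\cK\sh{-1}$ is a bijection $\pi(\cM(0,0,3))\to\pi(\cM(0,2,2))$.
\end{proposition}
\begin{proof}
Let $F$ be the object to be added. Over $\bar k$, let $B=\bigoplus B_\nu$ be a sum of objects $\cP_0(y)$ and $\cP_1(y)$ at general points, lying in the source component. By Lemmas \ref{lem_table}, \ref{lem_triangle} and \ref{lem_degenerate}, in both cases $F\oplus B$ is unobstructed and lies in the stated target, and $\Hom^3(F,B)=0$. By Proposition \ref{prop_add} and the long exact sequence, it suffices to find $\gamma\in\Hom^3(B,F)$ such that
\begin{equation}\label{eq_onto}
\gamma\circ-:\Hom(F,B)\to\Hom^3(F,F)
\end{equation}
is surjective.

$(1)$ Write $F_i=\cP_{-1}(p_i)$. For a general point $y$, let $y_i$ be the third point of $S$ on the line through $p_i$ and $y$. It does not lie in $P$.

Suppose $B_\nu=\cP_0(y)$. We use the triangle $F_i\to\cP_0(y)\to\cP_1(y_i)$. Since
$$\Hom^6(\cP_1(y_i),F_j)=\Hom^4(\cP_0(y_i),\cP_0(p_j))=0,$$
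every element of $\Hom^3(F_i,F_j)$ factors through $F_i\to B_\nu$. So one summand $\cP_0(y)$ allows us to put any prescribed element of $\Hom^3(F_i,F_j)$ in the image.

Suppose $B_\nu=\cP_1(y)$. Let $\gamma_\nu\in\Hom^3(B_\nu,F_j)$ be the connecting map of the triangle $F_j\to\cP_0(y_j)\to\cP_1(y)$. Since
$$\Hom^3(F_i,\cP_0(y_j))=\Hom^4(\cP_0(p_i),\cP_0(y_j))=0,$$
composition with $\gamma_\nu$ maps $\Hom(F_i,B_\nu)$ onto $\Hom^3(F_i,F_j)$. So one summand $\cP_1(y)$ allows us to put all of $\Hom^3(F_i,F_j)$ in the image.

For fixed $i$, the three spaces $\Hom^3(F_i,F_j)$ have dimensions $2,1,1$. Our hypothesis on $(b,c)$ thus provides enough summands to find a $\gamma$ for which $\Hom(F_i,B)\to\Hom^3(F_i,F)$ is surjective. This is an open condition on $\gamma$, so a general $\gamma$ satisfies it for $i=1,2,3$.

$(2)$ Since $f$ has no quadratic part, $\Hom^\bullet(\cK,\cK)$ is the exterior algebra on
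$$V=\Hom^1(\cK,\cK)=\Ext^1_{A_S}(k,k(-1)),$$
which is the four dimensional space underlying $\mathbb P^3$ \cite[Section 5]{Dyc}. For $y\in S(\bar k)$, the composite $\cK\to\cP_1(y)\to\cK\sh1$ of maps from Lemma \ref{lem_triangle}$(2)$ is the extension class of the length two quotient of $A_y$. This is a vector representing $y$, which we again denote by $y$.

Let $B=\bigoplus_{\nu=1}^3\cP_1(y_\nu)$. Choose $v_1,v_2$ such that $y_1,v_1,y_2,v_2$ is a basis of $V_{\bar k}$, and put $v_3=0$. Let $\gamma$ have components
$$\cP_1(y_\nu)\longrightarrow\cK\sh1\xrightarrow{\ v_\nu\ }\cK\sh2=F\sh3 .$$
Composing with the maps $F\xrightarrow{w}\cK\to\cP_1(y_\nu)$, we see that the image of \eqref{eq_onto} contains $v_\nu\wedge y_\nu\wedge w$ for all $w\in V_{\bar k}$. These elements span $\Lambda^3V_{\bar k}$.
\end{proof}

\subsection{Hilbert schemes and components}
Let $I_Z\subset A_S$ denote the ideal of $Z\subset S$, so that $I_Z^{\st}=A_Z^{\st}\sh{-3}$.

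\begin{proposition}\label{prop_hilb}
Let $d\geq5$, and let $(b,c)$ be as in Proposition \ref{prop_staircase}. For the generic point $Z$ of $S^{[d]}$, the object $I_Z^{\st}$ is unobstructed, and its component $\cM_d$ is $\cM(0,b,c)\sh i$ for some $i$. The map $[I_Z^{\st}]:\pi(S^{[d]})\to\pi(\cM_d)$ is bijective.
\end{proposition}
\begin{proof}
Let $\mathcal H\subset S^{[d]}$ be the open set where the Hilbert function is $\min(h(j),d)$. Over $\mathcal H$ the ideals $I_Z$ form a flat family $I$ of graded modules. Let $Z_0\in \mathcal H$ be the closed point given by Proposition \ref{prop_staircase}.

The module $I_{Z_0}$ has depth $2$ over a Gorenstein ring of dimension $3$, so $\Ext^j(I_{Z_0},A_S)=0$ for $j\geq2$. By cohomology and base change, homogeneous generators of $\Ext^1(I_{Z_0},A_S)$ extend over a neighbourhood $\mathcal H'$ of $Z_0$. They define a flat family of extensions
\begin{equation}\label{eq_approx}
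0\to L\to N\to I\to0
\end{equation}
with $L$ a fixed graded free $A_S$-module. At $Z_0$ we have $\Ext^{>0}(N,A_S)=0$, so there $N$ is maximal Cohen--Macaulay. After shrinking $\mathcal H'$, the family $N$ has a free resolution of length one over $A$. Hence $N=\coker E$ for a family $E$ of factorizations on a fixed space $W$, and $E_Z\cong I_Z^{\st}$. The first assertion now follows from Proposition \ref{prop_staircase} and Lemma \ref{lem_degenerate}. Shrinking again, we get a morphism $\mathcal H'\to\cM_d\subset U(W)$.

Let $Y$ be the scheme of pairs $(E,\psi)$, where $E\in\cM_d$ and $\psi:L\to A_S\otimes W_{\mathrm{even}}$ has weight zero, such that the induced map of vector bundles $\widetilde L\to\widetilde{\coker E}$ on $S$ is injective with torsion free cokernel. It is open in the product of $\cM_d$ with a vector space. The sequence \eqref{eq_approx} lifts our morphism to $s:\mathcal H'\to Y$. In particular $Y$ is nonempty and $\pi(Y)=\pi(\cM_d)$.

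The cokernels form a flat family of torsion free sheaves over $Y$. Along $s$ they are ideal sheaves of colength $d$. Since $Y$ is connected and $H^1(\oh_S)=0$, they all have rank one and trivial determinant. They therefore define a morphism $r:Y\to S^{[d]}$ \cite[Example 4.3.6]{HL}, and $rs$ is the inclusion of $\mathcal H'$. So the map $[I_Z^{\st}]$, which is induced by $s$, is injective.

Conversely, let $(E,\psi)$ be the generic point of $Y$ and let $Z=r(E,\psi)$, which lies in $\mathcal H'$. We have $H^1(\oh_S(j))=0$ for all $j$, and $\coker E$ has depth $3$. Taking twisted global sections thus gives an exact sequence $0\to L\to\coker E\to I_Z\to0$. Hence $E\cong I_Z^{\st}$. So the bijection $\pi(Y)\to\pi(\cM_d)$ factors through $[I_Z^{\st}]$, which is therefore surjective.
\end{proof}

\subsection{The cycle class}
Let $G$ be the quotient of $K_0(S)$ by the classes of the line bundles $\oh_S(j)$, $j\in\mathbb Z$.

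\begin{lemma}\label{lem_class}
$(1)$ The homomorphism $x\mapsto[\oh_x]$ embeds $A_0(S)$ in $G$.\\
$(2)$ There is a map $\kappa:\cN\to G$ with the following properties. Adding a fixed object translates $\kappa$ by a constant. We have $\kappa(\xi\sh1)=-[\oh_S(-1)]\,\kappa(\xi)$. The composite of $\kappa$ with the bijection of Proposition \ref{prop_hilb} sends $Z\in S^{[d]}(k)$ to $-[\oh_Z]$.
\end{lemma}
\begin{proof}
$(1)$ Suppose that a cycle $z$ of degree zero has class $\sum m_j[\oh_S(j)]$ in $K_0(S)$. This class has Hilbert polynomial zero, so $\sum m_jT^j$ is divisible by $(T-1)^3$. Three general planes have no common point on $S$, hence $([\oh_S(1)]-1)^3=0$. So the class vanishes, and so does its second Chern class $-z$.

$(2)$ Let $Y$ be a smooth variety. The restriction $K_0(S\times Y)\to K_0(S_{k(Y)})$ is surjective. A class in its kernel restricts to zero over every point of $Y$, as one sees by specializing along a regular system of parameters \cite[Section 20.3]{Ful}. Thus $Y\mapsto K_0(S_{k(Y)})$ is a contravariant functor on smooth varieties, and it inverts birational morphisms. So each $\xi\in\pi(Y)$ defines a homomorphism $\xi^*:K_0(S_{k(Y)})\to K_0(S)$, naturally in $Y$, which is restriction to the fibre when $\xi$ comes from a $k$-point.

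For $\xi\in\pi(U(W))$, let $\kappa(\xi)$ be the image in $G$ of $\xi^*[\widetilde{\coker E}]$, where $E$ is the universal factorization. Trivial summands do not change it. Over any field, the sheaf $\widetilde{\coker N^{\st}}$ has the same class as $\widetilde N$ modulo the line bundles $\oh_S(j)$. The three properties follow, since $\sh2$ is the twist by $\oh_S(1)$ and $\sh3$ is the shift.
\end{proof}

\begin{definition}
A component $\cM$ is \emph{good} if $\kappa$ is injective on $\pi(\cM)$, and its image is empty or a coset of $A_0(S)$.
\end{definition}

Multiplication by $[\oh_S(-1)]$ is an automorphism of $G$ which is the identity on $A_0(S)$. So $\cM$ is good if and only if $\cM\sh1$ is good. Likewise the source of a bijection in Proposition \ref{prop_moves} is good if and only if its target is good. Finally, $\cM_d$ is good if and only if $\cl_d$ is injective and its image is empty or equal to $\CH_0(S)_d$.

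\begin{theorem}\label{thm_cubic}
Let $S$ be a smooth cubic surface over $k$. Then $\cl_d$ is bijective for every $d\geq8$.
\end{theorem}
\begin{proof}
We first show that $\cM(0,b,c)$ is good whenever $n:=b+c\geq3$.

\textbf{Case I}: $n$ is large.

By the second case of Proposition \ref{prop_staircase}, $\cM(0,b,c)$ is equal to $\cM_{d'}$ up to a power of $\sh1$, where $d'=h(n-1)+n-1+b$. It is good by Theorem \ref{thm_negative}.

\textbf{Case II}: $n\geq4$, or $n=3$ and $c\in\{1,2\}$.

We argue by descending induction on $n$, using Proposition \ref{prop_moves}$(1)$ and \eqref{eq_relations}. If $c\geq3$, we may replace $\cM(0,b,c)$ by $\cM(3,b,c)=\cM(0,b+3,c-3)$, which has the same $n$. So we may assume $c\leq2$. Then we may replace $\cM(0,b,c)$ by
$$\cM(3,b,c)\sh1=\cM(3-c,b+c,0)\sh1=\cM(0,3-c,b+c).$$
This increases $n$ by $3-c>0$.

\textbf{Case III}: $n=3$ and $c\in\{0,3\}$.

We have $\cM(0,3,0)\sh1=\cM(0,0,3)$. By Proposition \ref{prop_moves}$(2)$ we are reduced to $\cM(0,2,2)$, which is covered by Case II.

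Now let $d\geq8$. In Proposition \ref{prop_staircase} we have either $m\geq3$, or $m=2$ and $r\geq4$. In both cases $b+c\geq3$, so $\cM_d$ is good. It remains to see that $\pi(\cM_d)$ is nonempty if $\CH_0(S)_d$ is nonempty. If $3$ divides $d$, a multiple of $P$ is an effective cycle of degree $d$. Otherwise $S$ has zero-cycles of every degree. The bijections used above identify $\pi(\cM_d)$ with $\pi(S^{[d']})$ for some $d'$ in the range of Theorem \ref{thm_negative}, and this set is nonempty by that theorem.
\end{proof}

\section{Further questions: the cycle map in small degrees}\label{sec_questions}

For $d=6$, Proposition \ref{prop_staircase} leads to the component $\cM(0,1,1)$, to which Proposition \ref{prop_moves} does not apply. So we do not know whether the range in Theorem \ref{thm_cubic} is optimal for surfaces without rational points.

\begin{quest}
Let $S$ be a smooth cubic surface with $S(k)=\emptyset$. Are $\cl_3$ and $\cl_6$ bijective?
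\end{quest}

Nor does our method decide the classical question in degree one.

\begin{quest}
Are two rationally equivalent $k$-points $x,y$ of a smooth cubic surface always $R$-equivalent?
\end{quest}

What Theorem \ref{thm_cubic} gives in this direction is a fixed auxiliary cycle. For any effective cycle $w$ of degree $7$, the points $x$ and $y$ are rationally equivalent if and only if subschemes with cycles $x+w$ and $y+w$ are $R$-equivalent in $S^{[8]}$.

\begin{thebibliography}{LLPZ24}

\bibitem[APR22]{APR} M. Altavilla, M. Petkovi\'c and F. Rota, \emph{Moduli spaces on the Kuznetsov component of Fano threefolds of index 2}, \'Epijournal G\'eom. Alg\'ebrique 6 (2022).

\bibitem[AS26]{AS} V. Alexeev and S. Schreieder, \emph{Two proofs of the Cassels--Swinnerton-Dyer conjecture for cubic surfaces}, arXiv:2609.15930.

\bibitem[Buc21]{Buc} R.-O. Buchweitz, \emph{Maximal Cohen--Macaulay modules and Tate cohomology}, Math. Surveys Monogr. 262, Amer. Math. Soc., 2021.

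\bibitem[Che98]{Che} J. Cheah, \emph{Cellular decompositions for nested Hilbert schemes of points}, Pacific J. Math. 183 (1998), 39--90.

\bibitem[Cor76]{Cor} D. F. Coray, \emph{Algebraic points on cubic hypersurfaces}, Acta Arith. 30 (1976), 267--296.

\bibitem[CT83]{CT83} J.-L. Colliot-Th\'el\`ene, \emph{Hilbert's Theorem 90 for $K_2$, with application to the Chow groups of rational surfaces}, Invent. Math. 71 (1983), 1--20.

\bibitem[CT20]{CT20} J.-L. Colliot-Th\'el\`ene, \emph{Z\'ero-cycles sur les surfaces de del Pezzo (Variations sur un th\`eme de Daniel Coray)}, Enseign. Math. 66 (2020), 447--487.

\bibitem[CTC79]{CTC} J.-L. Colliot-Th\'el\`ene and D. Coray, \emph{L'\'equivalence rationnelle sur les points ferm\'es des surfaces rationnelles fibr\'ees en coniques}, Compositio Math. 39 (1979), 301--332.

\bibitem[CTS87]{CTSk} J.-L. Colliot-Th\'el\`ene and A. N. Skorobogatov, \emph{$R$-equivalence on conic bundles of degree 4}, Duke Math. J. 54 (1987), 671--677.

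\bibitem[Dyc11]{Dyc} T. Dyckerhoff, \emph{Compact generators in categories of matrix factorizations}, Duke Math. J. 159 (2011), 223--274.

\bibitem[Eis80]{Eis} D. Eisenbud, \emph{Homological algebra on a complete intersection, with an application to group representations}, Trans. Amer. Math. Soc. 260 (1980), 35--64.

\bibitem[Ful98]{Ful} W. Fulton, \emph{Intersection theory}, second edition, Springer, 1998.

\bibitem[HL10]{HL} D. Huybrechts and M. Lehn, \emph{The geometry of moduli spaces of sheaves}, second edition, Cambridge Univ. Press, 2010.

\bibitem[Kra10]{Kra} D. Krashen, \emph{Zero cycles on homogeneous varieties}, Adv. Math. 223 (2010), 2022--2048.

\bibitem[KS15]{KS} B. Kahn and R. Sujatha, \emph{Birational geometry and localisation of categories}, with appendices by J.-L. Colliot-Th\'el\`ene and O. Gabber, Doc. Math., Extra Vol. Merkurjev (2015), arXiv:0805.3753.

\bibitem[LLPZ24]{LLPZ} C. Li, Y. Lin, L. Pertusi and X. Zhao, \emph{Higher dimensional moduli spaces on Kuznetsov components of Fano threefolds}, arXiv:2406.09124.

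\bibitem[LZ24]{LZ} Y. Li and S. Zhang, \emph{Linear subspaces of the intersection of two quadrics via Kuznetsov component}, arXiv preprint, 2024.

\bibitem[Ma19]{Ma} Q. Ma, \emph{Closed points on cubic hypersurfaces}, arXiv:1908.03139.

\bibitem[Orl09]{Orl} D. Orlov, \emph{Derived categories of coherent sheaves and triangulated categories of singularities}, in Algebra, arithmetic, and geometry, Vol. II, Progr. Math. 270, Birkh\"auser, 2009, 503--531.

\bibitem[Por24]{Por} M. Porzio, \emph{On the stable birationality of Hilbert schemes of points on surfaces}, arXiv preprint, 2024.

\bibitem[Voi25]{Voi} C. Voisin, \emph{Rank 2 vector bundles and degrees of points of del Pezzo surfaces}, arXiv:2509.17996.

\end{thebibliography}

\end{document}
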